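\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=25mm]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcI}{\mathcal I}
\newcommand{\mcM}{\mathcal M}
\newcommand{\mcP}{\mathcal P}
\newcommand{\gtm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)}}

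\begin{document}

\title[\'Etale topology of surface singularities]{A note on \'etale topology and topological type of surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A normal variety over a number field can be reconstructed from its \'etale topos.
We solve the corresponding local problem for normal surface singularities over algebraically closed fields of characteristic zero.
Two formal, or two complex analytic, singularities have equivalent \'etale topoi if and only if they have the same weighted resolution graph and their residue fields have the same cardinality.
Over $\CC$, the \'etale topos is therefore a complete invariant of the oriented topological type.
The graph is already determined by the abelian-by-central quotient of the absolute Galois group of the function field, together with the inertia groups of curves.
The main step is to recover the intersection matrix of a resolution from the intersection numbers of curves on the singularity.
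\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By a \textit{surface singularity} we mean a scheme $X=\Spec R$, where $R$ is an excellent henselian normal local domain of dimension two whose residue field $k$ is algebraically closed of characteristic zero.
We call $X$ \textit{formal} if $R$ is complete, and \textit{analytic} if $R$ is the local ring of a complex analytic space.
A \textit{branch} on $X$ is a prime ideal of height one.
An analytic singularity is a cone over a closed oriented $3$-manifold, its \textit{link}, and the topological classification is known by the work of Mumford \cite{Mumford} and Neumann \cite{Neumann}.

\begin{fact}\label{fact:neumann}
The links of two analytic surface singularities are orientation-preservingly homeomorphic if and only if the singularities have good resolutions with isomorphic dual graphs, weighted by genera and self-intersection numbers.
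\end{fact}

The scheme $X$ also carries topologies of a purely algebraic nature.
Grothendieck \cite{Grothendieck} proposed to reconstruct schemes from their \'etale topoi.
Voevodsky \cite{Voevodsky} did so for normal varieties over finitely generated fields of characteristic zero, and Carlson, Haine and Wolf \cite{CHW} extended his theorem.
A normal complex projective variety of dimension at least two is even determined as a scheme by its Zariski topology \cite{KLOS}.
These theorems use the arithmetic of the base field or global linear systems, and neither is available on $X$.
The local reconstruction problem asks: \textit{when do two surface singularities have equivalent \'etale topoi?}
Dimension two is the first case of interest, since all strictly henselian discrete valuation rings of residue characteristic zero have the same \'etale topos.

To our knowledge, the answer was known only for coarser invariants.
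The Zariski topology of $X$ records just the cardinality of the set of branches.
The topology of the space of valuations centred at the singular point does not see the weights of the resolution graph, by de Felipe \cite{deFelipe}.
The \'etale fundamental group of the punctured spectrum detects regularity \cite{Flenner}, and Wilkes \cite{Wilkes} classified the profinite completions of fundamental groups of closed graph manifolds, but this group does not distinguish the cyclic quotient singularities of a given order.
Harbater and Stevenson \cite{HS} studied the absolute Galois group of $k((x,y))$ through embedding problems, without comparing different singularities.

We give a complete answer, and show that only a small part of the topos is needed.
Let $K$ be the fraction field of $R$ and $G$ its absolute Galois group.
Let $G^c$ be the quotient of $G$ by the closure of $[G,[G,G]]$, and let $G^c(\ell)$ be the maximal pro-$\ell$ quotient of $G^c$.
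These are the abelian-by-central groups of Bogomolov's programme for function fields \cite{Bogomolov, BT, Pop}.
Each branch determines a conjugacy class of inertia groups in $G$.
They are isomorphic to $\hZ$, and once roots of unity are fixed they have canonical generators, which we call \textit{meridians} (Subsection~\ref{subsec:meridians}).
Objects attached to a singularity $X_i$ carry the index $i$.

\begin{thm}\label{thm:main}
Let $X_1$ and $X_2$ be surface singularities, both formal or both analytic, and let $\ell$ be a prime.
The following are equivalent.
\begin{enumerate}
	\item The \'etale topoi of $X_1$ and $X_2$ are equivalent.
	\item Some isomorphism $G_1\to G_2$ maps the set of inertia groups of branches on $X_1$ onto the corresponding set for $X_2$.
	\item Some isomorphism $G_1^c\to G_2^c$ does the same for the images of these groups in the abelianizations.
	\item Some isomorphism $G_1^c(\ell)\to G_2^c(\ell)$ maps the set of meridians of branches on $X_1$ onto the corresponding set for $X_2$, in the abelianizations.
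	\item $X_1$ and $X_2$ have good resolutions with isomorphic weighted dual graphs, and $\#k_1=\#k_2$.
\end{enumerate}
In the analytic case, they hold if and only if the links are orientation-preservingly homeomorphic.
\end{thm}

Thus the \'etale topos retains every genus and self-intersection number, and no analytic moduli.
For example, the singularities $x^2+y^7+z^{14}=0$ and $x^3+y^4+z^{12}=0$ have equivalent \'etale topoi and isomorphic absolute Galois groups, although their multiplicities differ.

Theorem~\ref{thm:main} rests on a more precise statement, valid for all surface singularities.
We call a bijection between the branches on $X_1$ and those on $X_2$ \textit{equisingular} if it preserves the embedded resolution graph of every finite set of branches (Definition~\ref{def:equising}).
Theorems~\ref{thm:reconstruction} and~\ref{thm:realization} and Lemma~\ref{lem:topos} together give the following.

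\begin{thm}\label{thm:bijections}
Let $X_1$ and $X_2$ be arbitrary surface singularities.
A bijection between their sets of branches is induced by an equivalence of \'etale topoi if and only if it is equisingular.
Moreover, every isomorphism as in Theorem~\ref{thm:main}~{\rm(iii)} maps all meridians to the $u$-th powers of meridians in the abelianization, for a single $u\in\hZ^\times$.
\end{thm}

The difficulty in recovering the graph is that exceptional curves are not points of $X$.
In addition, a profinite isomorphism need not respect integral structures or orientations.
We first read off from $G^c$ the intersection number of any two branches; positivity of these numbers removes the ambiguity by profinite units.
We then obtain each exceptional curve from a sequence of branches with constant mutual intersection number, and recognize resolutions by a unimodularity argument.
The converse follows from plumbing and compactness.

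\begin{rem}
Inertia groups are part of the data in Theorem~\ref{thm:main}, much as the ramification filtration is in Mochizuki's theorem on $p$-adic fields \cite{Mochizuki}.
We make no assertion about $G$ without this structure, or about $G^c(\ell)$ with inertia groups in place of meridians.
Our argument does not use the profinite rigidity of graph manifolds, which concerns full profinite completions rather than nilpotent quotients.
\end{rem}

Section~\ref{sec:prelim} fixes notation for resolutions, intersection numbers and meridians.
Section~\ref{sec:intersection} recovers resolution graphs, apart from genera, from intersection numbers of branches.
Section~\ref{sec:galois} recovers these numbers and the genera from Galois groups.
Section~\ref{sec:topos} constructs equivalences of topoi and proves Theorem~\ref{thm:main}.
Section~\ref{sec:applications} gives applications.
The Appendix derives the comparison of fundamental groups that we need from standard theorems.

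%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $X=\Spec R$ be a surface singularity with closed point $\gtm$, and let $\mcP$ be its set of branches.
For a finite set $S\subset\mcP$, put $U_S:=X\setminus(S\cup\{\gtm\})$.
Homomorphisms of profinite groups are assumed to be continuous.
We refer to \cite{Lipman} for intersection theory, factorization into blow-ups and contraction of $(-1)$-curves on resolutions of $X$.

\subsection{Resolution graphs}

A \textit{good resolution} of $X$ is a projective birational morphism $\pi\colon Y\to X$ such that $Y$ is regular and $Z:=\pi^{-1}(\gtm)_{\rm red}$ is a curve with simple normal crossings.
In particular, $Y\ne X$ even if $X$ is regular.
Let $V(Y)$ be the set of components of $Z$.
A closed point of $Z$ is \textit{free} if it lies on only one component.
Any two good resolutions are dominated by a third through blow-ups of points.
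We identify a component with its strict transforms, and put $\mcD:=\bigcup_Y V(Y)$.
Counting blow-ups shows that $\#\mcD=\#k$.

The strict transform $\tilde p\subset Y$ of a branch $p$ is integral and finite over the henselian ring $R$, so it meets $Z$ in exactly one point.
We call $p$ a \textit{curvette} of $E\in V(Y)$ if $\tilde p\cdot E=\tilde p\cdot Z=1$.
There is a curvette through every free point: take the closure of a regular local curve transverse to $Z$.

We say that $Y$ is a good resolution of a finite set $S\subset\mcP$ if the members of $S$ are curvettes with disjoint strict transforms.
In this case, $\Gamma(Y,S)$ denotes the dual graph of $Z$, with the vertex $E$ weighted by its genus $g(E)$ and by $E^2$, and with an arrow for each $p\in S$.

\begin{defin}\label{def:equising}
A bijection $\varphi\colon\mcP_1\to\mcP_2$ is \textit{equisingular} if, for every finite $S\subset\mcP_1$, there are good resolutions $Y_1$ of $S$ and $Y_2$ of $\varphi(S)$ and an isomorphism $\Gamma(Y_1,S)\to\Gamma(Y_2,\varphi(S))$ of weighted graphs that acts on the arrows as $\varphi$.
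\end{defin}

\subsection{Intersection numbers}

We use Mumford's rational intersection theory \cite{Mumford}.
The matrix $Q=(E\cdot F)_{E,F\in V(Y)}$ is negative definite.
Since $Z$ is connected, the entries $b(E,F)$ of $-Q^{-1}$ are positive.
For a branch $p$, put
\[ v_E(p):=\sum_{F\in V(Y)}b(E,F)\,(\tilde p\cdot F). \]
Then $\pi^\ast p:=\tilde p+\sum_E v_E(p)E$ has degree zero on every component of $Z$.
For distinct branches $p$ and $q$, put
\begin{align}\label{eq:pairing}
	p\cdot q:=\tilde p\cdot\tilde q+\sum_{E\in V(Y)}v_E(p)\,(\tilde q\cdot E).
\end{align}
This is a positive rational number, symmetric in $p$ and $q$.
If $p$ is a curvette of $F$, then $v_E(p)=b(E,F)$.

The numbers $b(E,F)$, $v_E(p)$, $p\cdot q$ and $|\det Q|$ do not depend on the good resolution used to compute them.
We fix a positive multiple $N$ of $\det Q$, so that the first three lie in $N^{-1}\ZZ$.
When two singularities are compared, we use the same $N$ for both.
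A principal divisor on $Y$ has degree zero on every component of $Z$, and hence
\begin{align}\label{eq:ord}
	\ord_E(f)=\sum_{p\in\mcP}v_E(p)\ord_p(f) \qquad (f\in K^\times,\ E\in\mcD).
\end{align}

\subsection{Meridians}\label{subsec:meridians}

The field $K$ contains all roots of unity.
Fix a compatible system $(\zeta_n)_n$ of primitive $n$-th roots of unity.
Let $w\in\mcP\cup\mcD$, and let $\bar w$ be an extension of $\ord_w$ to an algebraic closure $\overline K$.
The inertia group of $\bar w$ in $G=\Gal(\overline K/K)$ is isomorphic to $\hZ$, and is central in the decomposition group.
The \textit{meridian} of $\bar w$ is the generator of the inertia group that multiplies $f^{1/n}$ by $\zeta_n^{\ord_w(f)}$ for all $f\in K^\times$ and all $n$.
Its conjugacy class depends only on $w$.
The group $\pi_1(U_S)$ is the quotient of $G$ by the closed normal subgroup generated by the meridians of the branches outside $S$, and
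\begin{align}\label{eq:limit}
	G=\varprojlim_S\pi_1(U_S).
\end{align}

Let $\Lambda$ be $\hZ$ or $\ZZ_\ell$, and let $G^c_\Lambda$ be $G^c$ or $G^c(\ell)$ accordingly.
Kummer theory identifies its abelianization with the torsion-free group
\[ A:=\Hom(K^\times,\Lambda), \]
which we write additively.
The image in $A$ of a meridian of $w$ is $\mu_w:=\ord_w$.
Let $I_w=\Lambda\mu_w$ and $D_w$ be the images in $A$ of the inertia and decomposition groups.
Every sum $\sum_{p\in\mcP}a_p\mu_p$ with $a_p\in\Lambda$ converges in $A$, because each $f\in K^\times$ has finitely many zeros and poles.
In this notation, (\ref{eq:ord}) reads
\begin{align}\label{eq:mu_E}
	N\mu_E=\sum_{p\in\mcP}Nv_E(p)\,\mu_p.
\end{align}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Intersection numbers of branches and resolution graphs}\label{sec:intersection}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Garc\'ia Barroso, Gonz\'alez P\'erez, Popescu-Pampu and Ruggiero \cite{GGPR} related the numbers $p\cdot q$ to the shape of the dual graph.
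We show that these numbers determine the intersection matrix itself, even when they are known only up to a common factor.

For a non-empty finite set $V\subset\mcD$, the matrix $b_{VV}:=(b(E,F))_{E,F\in V}$ is positive definite.
For $F,F'\in\mcD\setminus V$, define the Schur complement
\[ b^V(F,F'):=b(F,F')-b_{FV}\,b_{VV}^{-1}\,b_{VF'}, \]
where $b_{FV}$ and $b_{VF'}$ are the evident row and column.

\begin{lem}\label{lem:schur}
Let $V\subset\mcD$ be a non-empty finite set.
\begin{enumerate}
	\item If $V(Y)=V\sqcup W$ for a good resolution $Y$, then $(b^V(F,F'))_{F,F'\in W}=-Q_{WW}^{-1}$, where $Q_{WW}$ is the intersection matrix of $W$ on $Y$.
	\item If $V=V(Y)$ for a good resolution $Y$, then $b^V$ takes integer values.
	\item There is $F\in\mcD\setminus V$ with $b^V(F,F)=1$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is the formula for the inverse of a block matrix.
For (ii), blow up points of $Y$ until two given members of $\mcD\setminus V$ appear.
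The new components span a unimodular lattice, so (i) applies.
For (iii), take $Y$ with $V\subset V(Y)$, and blow up a free point of a component belonging to $V$.
The new curve $F$ has $F^2=-1$ and meets no other component outside $V$, so (i) gives $b^V(F,F)=1$.
\end{proof}

\begin{lem}\label{lem:psi}
Let $\varphi\colon\mcP_1\to\mcP_2$ be a bijection.
Assume that there is $c\in\QQ_{>0}$ with $\varphi(p)\cdot\varphi(q)=c\,(p\cdot q)$ for all $p\ne q$.
Then $c=1$, and there is a bijection $\psi\colon\mcD_1\to\mcD_2$ such that
\[ v_{\psi(E)}(\varphi(p))=v_E(p), \qquad b(\psi(E),\psi(F))=b(E,F) \]
for all $E,F\in\mcD_1$ and $p\in\mcP_1$.
\end{lem}
\begin{proof}
Let $E\in\mcD_1$.
On a good resolution containing $E$, choose curvettes $p_1,p_2,\dots$ through distinct free points of $E$.
By (\ref{eq:pairing}), we have $p_m\cdot p_n=b(E,E)$ for $m\ne n$.
For each fixed $p\in\mcP_1$, we also have $p\cdot p_n=v_E(p)$ when $n$ is large.
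Put $q_n:=\varphi(p_n)$.

Start with any good resolution of $X_2$.
If infinitely many of the $\tilde q_n$ pass through one point, keep only those terms of the sequence, blow up that point, and repeat.
Two branches that survive $j$ steps have strict transforms with intersection number at least $j$ on the initial resolution.
By (\ref{eq:pairing}), this number is at most $q_m\cdot q_n=c\,b(E,E)$.
Hence the process stops, on a good resolution $Y'$ where each point lies on only finitely many of the remaining $\tilde q_n$.
After passing to a subsequence, the $\tilde q_n$ pass through distinct free points of one component $E'\in V(Y')$.

For fixed $p\in\mcP_1$ and large $n$, formula (\ref{eq:pairing}) now gives
\[ c\,v_E(p)=\varphi(p)\cdot q_n=(\tilde q_n\cdot E')\,v_{E'}(\varphi(p)). \]
So $\tilde q_n\cdot E'$ is eventually a constant integer $d\geq1$, and $c\,v_E=d\,(v_{E'}\circ\varphi)$.
The same argument for $\varphi^{-1}$ gives $E''\in\mcD_1$ and an integer $d'\geq1$ with $c^{-1}(v_{E'}\circ\varphi)=d'\,v_{E''}$.
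Therefore $v_E=dd'\,v_{E''}$.

Distinct components $F,F'$ have non-proportional functions $v_F,v_{F'}$, because their values on curvettes of $F$ and $F'$ form a positive definite matrix.
Hence $E''=E$ and $d=d'=1$.
For the same reason $E'$ is determined by $E$.
Thus $\psi(E):=E'$ defines a bijection with $v_{\psi(E)}\circ\varphi=c\,v_E$.

Let $F\in\mcD_1$.
Since $d=1$, almost all $q_n$ are curvettes of $\psi(E)$ on $Y'$.
This remains true after finitely many blow-ups that make $\psi(F)$ appear, and likewise for the $p_n$ and $F$.
For large $n$ we obtain
\[ b(\psi(E),\psi(F))=v_{\psi(F)}(q_n)=c\,v_F(p_n)=c\,b(E,F). \]
Consequently $\psi$ multiplies all Schur complements by $c$.
Take $V=V(Y_1)$ for a good resolution $Y_1$ of $X_1$.
Lemma~\ref{lem:schur} (ii) for $V$ and (iii) for $\psi(V)$ show that $1\in c\ZZ$.
By symmetry $1\in c^{-1}\ZZ$, so $c=1$.
\end{proof}

\begin{thm}\label{thm:graph}
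Let $\varphi$ and $\psi$ be as in Lemma~\ref{lem:psi}.
For every finite $S\subset\mcP_1$, there are good resolutions $Y_1$ of $S$ and $Y_2$ of $\varphi(S)$ such that $\psi$ and $\varphi$ give an isomorphism $\Gamma(Y_1,S)\to\Gamma(Y_2,\varphi(S))$ of graphs with arrows that preserves self-intersection numbers.
In particular, $\varphi$ is equisingular if $\psi$ preserves genera.
\end{thm}
\begin{proof}
Fix a good resolution $Y_0$ of $X_2$.
Choose a good resolution $Y_1$ of $S$ such that $V:=V(Y_1)$ contains $\psi^{-1}(V(Y_0))$ and no two members of $S$ meet the same component.
Among the good resolutions of $X_2$ that dominate $Y_0$ and contain all components in $\psi(V)$, let $Y_2$ be one with the fewest components.
We claim that $W:=V(Y_2)\setminus\psi(V)$ is empty.

By Lemma~\ref{lem:schur} (ii) and Lemma~\ref{lem:psi}, the function $b^{\psi(V)}$ takes integer values.
By Lemma~\ref{lem:schur} (i), the lattice $L_W$ spanned by $W$ is then unimodular.
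It is contained in the lattice $L$ spanned by the curves contracted by $Y_2\to Y_0$, because $V(Y_0)\subset\psi(V)$.
Unimodularity gives $L=L_W\oplus L_W^\perp$.

Write $Y_2\to Y_0$ as a sequence of blow-ups of points.
The total transforms $e_1,\dots,e_r$ of their exceptional curves form a basis of $L$ with $e_j^2=-1$.
As $L$ is negative definite, each $e_j$ lies in $L_W$ or in $L_W^\perp$.
If $W\ne\emptyset$, some $e_j$ lies in $L_W$, so all components of the divisor $e_j$ belong to $W$.
The last of these components to be created is a $(-1)$-curve on $Y_2$.
Contracting it gives a regular surface dominating $Y_0$, hence a good resolution, which still contains $\psi(V)$.
This contradicts the choice of $Y_2$, and proves the claim.

Thus $V(Y_2)=\psi(V)$.
The intersection matrix $Q=-b_{VV}^{-1}$ and the vectors
\[ (\tilde p\cdot E)_{E\in V}=-Q\,(v_E(p))_{E\in V} \]
are the same on both sides, by Lemma~\ref{lem:psi}.
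Hence the members of $\varphi(S)$ are curvettes of distinct components of $Y_2$, and $Y_2$ is a good resolution of $\varphi(S)$.
These intersection numbers determine the edges, the arrows and the self-intersection numbers.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Abelian-by-central Galois groups of surface singularities}\label{sec:galois}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We keep the notation of Subsection~\ref{subsec:meridians}, with $\Lambda=\hZ$ or $\ZZ_\ell$.
The first two lemmas locate the intersection numbers of branches inside $A$.

\begin{lem}\label{lem:independent}
If $\sum_{p\in\mcP}a_p\mu_p=0$ in $A$ with $a_p\in\Lambda$, then every $a_p$ is zero.
\end{lem}
\begin{proof}
The hypothesis says that $p\mapsto a_p$ defines a homomorphism $\Cl(R)\to\Lambda$.
Let $Y$ be a good resolution.
The Kummer sequence and proper base change give an injection
\[ \Pic(Y)/n\hookrightarrow H^2(Y,\ZZ/n(1))\cong H^2(Z,\ZZ/n(1))\cong(\ZZ/n)^{V(Y)}, \]
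which sends a line bundle to its degrees on the components of $Z$.
So a line bundle with all degrees zero has an $n$-th root, whose degrees are again zero.
Hence the kernel of $\Pic(Y)\to\ZZ^{V(Y)}$ is divisible.
The group $\Cl(R)$ is the quotient of $\Pic(Y)$ by the classes of the components of $Z$.
Since $\det Q\ne0$, it has a divisible subgroup of finite index.
As $\Lambda$ is torsion-free and has no non-zero divisible subgroup, $\Hom(\Cl(R),\Lambda)=0$.
\end{proof}

\begin{lem}\label{lem:longitude}
For every branch $p$, there is $\lambda_p\in A$ such that $D_p$ is a free $\Lambda$-module with basis $\mu_p,\lambda_p$, and
\begin{align}\label{eq:longitude}
	N\lambda_p\equiv\sum_{q\ne p}N(p\cdot q)\,\mu_q \pmod{I_p}.
\end{align}
\end{lem}
\begin{proof}
The normalization of $R/p$ is a henselian discrete valuation ring with residue field $k$.
Let $\nu$ be its valuation, and let $z$ be a uniformizer of $R_p$.
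For $f\in K^\times$, let $\lambda_p(f)$ be the value of $\nu$ on the residue class of $fz^{-\ord_p(f)}$.
If $K_p$ is the henselization of $K$ at $p$, Hensel's lemma shows that $(\mu_p,\lambda_p)$ identifies $K_p^\times/K_p^{\times n}$ with $(\ZZ/n)^2$ for every $n$.
By Kummer theory, $\mu_p$ and $\lambda_p$ generate $D_p$.

If $\ord_p(f)=0$, then $\lambda_p(f)$ is the intersection number of $\tilde p$ with the divisor of $f$ on a good resolution.
By (\ref{eq:pairing}) and (\ref{eq:ord}), it equals $\sum_{q\ne p}(p\cdot q)\ord_q(f)$.
Applying this to $fz^{-\ord_p(f)}$ for arbitrary $f$ gives (\ref{eq:longitude}).
The independence of $\mu_p$ and $\lambda_p$ follows from (\ref{eq:longitude}) and Lemma~\ref{lem:independent}.
\end{proof}

The commutator of two elements of $G^c_\Lambda$ depends only on their images $a,a'\in A$.
We denote it by $[a,a']$; it is $\Lambda$-bilinear.
The next lemma is an elementary case of the theory of commuting pairs \cite{Bogomolov, BT}, and the use of the Steinberg relation comes from there.

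\begin{lem}\label{lem:centralizer}
For every $w\in\mcP\cup\mcD$, we have $D_w=\{a\in A\mid [a,\mu_w]=1\}$.
\end{lem}
\begin{proof}
One inclusion holds because the inertia group is central in the decomposition group.
Conversely, suppose that $[a,\mu_w]=1$.
Let $n$ be a positive integer, taken to be a power of $\ell$ if $\Lambda=\ZZ_\ell$.
By Kummer duality, it suffices to show that $a(f)\equiv0\pmod n$ whenever $f\in K^\times$ is an $n$-th power in the henselization at $w$.

After multiplying $f$ by an $n$-th power in $K^\times$, we have $\ord_w(1-f)\geq1$.
If the inequality is strict, we multiply further by $(1+z)^n$ for a uniformizer $z$.
So we may assume that $\ord_w(f)=0$ and $\ord_w(1-f)=1$.

By the Steinberg relation, the Kummer characters $G\to\ZZ/n$ of $f$ and $1-f$ have zero cup product.
They are therefore the two entries just above the diagonal of a homomorphism from $G$ to the group of upper unitriangular $3\times3$ matrices over $\ZZ/n$.
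This homomorphism factors through $G^c_\Lambda$.
Up to sign, the corner entry of the image of $[a,\mu_w]$ is
\[ a(f)\ord_w(1-f)-\ord_w(f)\,a(1-f)=a(f) \pmod n. \]
Hence $a(f)\equiv0\pmod n$.
\end{proof}

Let $B\subset A$ be the closed subgroup generated by the $\mu_p$ with $p\in\mcP$.

\begin{lem}\label{lem:genus}
For $E\in\mcD$, the pro-$\ell$ part of the image of $D_E$ in $A/B$ is a finitely generated $\ZZ_\ell$-module of rank $2g(E)$.
\end{lem}
\begin{proof}
We may assume that $\Lambda=\ZZ_\ell$.
Take a good resolution $Y$ with $E\in V(Y)$.
By (\ref{eq:mu_E}), the elements $\mu_F$ with $F\in V(Y)$ generate a finite subgroup of $A/B$.
By purity of the branch locus, the quotient by this subgroup is the maximal abelian pro-$\ell$ quotient of $\pi_1(Y)$.
Since $R$ is henselian, $\pi_1(Y)\cong\pi_1(Z)$ by proper base change \cite[XII]{SGA4}.
The image of $D_E$ in this quotient is the image of $\pi_1(E)$.
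Every abelian \'etale cover of $E$ extends to $Z$, by gluing it to trivial covers of the other components.
So this image is isomorphic to the maximal abelian pro-$\ell$ quotient of $\pi_1(E)$, which is $\ZZ_\ell^{2g(E)}$.
\end{proof}

\begin{thm}\label{thm:reconstruction}
Let $X_1$ and $X_2$ be surface singularities.
Let $\Phi\colon A_1\to A_2$ be induced by an isomorphism $G^c_{1,\Lambda}\to G^c_{2,\Lambda}$, and assume one of the following:
\begin{enumerate}[label={\rm(\alph*)}]
	\item $\Lambda=\hZ$, and $\Phi$ maps $\{I_p\mid p\in\mcP_1\}$ onto $\{I_q\mid q\in\mcP_2\}$;
	\item $\Lambda=\ZZ_\ell$, and $\Phi$ maps $\{\mu_p\mid p\in\mcP_1\}$ onto $\{\mu_q\mid q\in\mcP_2\}$.
\end{enumerate}
Then there are a unique $u\in\Lambda^\times$ and a unique bijection $\varphi\colon\mcP_1\to\mcP_2$ such that $\Phi(\mu_p)=u\,\mu_{\varphi(p)}$ for all $p\in\mcP_1$.
The bijection $\varphi$ is equisingular, and $\#k_1=\#k_2$.
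\end{thm}
\begin{proof}
By Lemma~\ref{lem:independent}, the groups $I_p$ are pairwise distinct and free of rank one.
Hence $\Phi(\mu_p)=u_p\,\mu_{\varphi(p)}$ for a unique bijection $\varphi$ and unique units $u_p$.
Lemma~\ref{lem:centralizer} gives $\Phi(D_p)=D_{\varphi(p)}$, so
\[ \Phi(\lambda_p)\equiv t_p\,\lambda_{\varphi(p)}\pmod{I_{\varphi(p)}} \]
for some $t_p\in\Lambda^\times$.
Apply $\Phi$ to (\ref{eq:longitude}), and compare the coefficients of $\mu_{\varphi(q)}$ by Lemma~\ref{lem:independent}.
In $\Lambda\otimes\QQ$ we obtain
\begin{align}\label{eq:ratio}
	\frac{\varphi(p)\cdot\varphi(q)}{p\cdot q}=\frac{u_q}{t_p}\qquad(p\ne q).
\end{align}

In case (a), the left side is a positive rational number that is a unit of $\hZ$, so it equals $1$.
Then $u_q=t_p$ whenever $p\ne q$, and all $u_q$ have a common value $u$.
In case (b), all $u_q$ equal $u:=1$.
The left side of (\ref{eq:ratio}) is then independent of $q$ and symmetric in $p$ and $q$, so it is constant.

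In both cases Lemma~\ref{lem:psi} gives a bijection $\psi\colon\mcD_1\to\mcD_2$, and in particular $\#k_1=\#k_2$.
Since $A_2$ is torsion-free, (\ref{eq:mu_E}) shows that $\Phi(\mu_E)=u\,\mu_{\psi(E)}$ for all $E\in\mcD_1$.
Hence $\Phi(D_E)=D_{\psi(E)}$ by Lemma~\ref{lem:centralizer}.
As $\Phi(B_1)=B_2$, Lemma~\ref{lem:genus} gives $g(\psi(E))=g(E)$.
By Theorem~\ref{thm:graph}, $\varphi$ is equisingular.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\'Etale topoi and equisingular bijections}\label{sec:topos}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now go in the opposite direction: from graphs to bijections of branches, then to Galois groups, and finally to topoi.

\begin{lem}\label{lem:existence}
Let $X_1$ and $X_2$ be both formal or both analytic, with $\#k_1=\#k_2$.
Let $Y_i$ be a good resolution of a finite, possibly empty, set $S_i\subset\mcP_i$.
For every isomorphism $\Gamma(Y_1,S_1)\to\Gamma(Y_2,S_2)$, the induced bijection $S_1\to S_2$ extends to an equisingular bijection $\mcP_1\to\mcP_2$.
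\end{lem}
\begin{proof}
Each component of $Z_i$ has $\#k_i$ closed points.
So there is a bijection $y\mapsto y'$ between the closed points of $Z_1$ and $Z_2$ that agrees with the given isomorphism on components, nodes and points of arrows.

In the analytic case, the branches whose strict transforms pass through $y$ correspond to the irreducible analytic curve germs at $y$ that are not contained in $Z_1$.
For each $y$, choose an isomorphism of analytic germs $(Y_1,y)\to(Y_2,y')$ that matches corresponding components of $Z_i$ and corresponding members of $S_i$.
This is possible because these curves have normal crossings.
The isomorphisms define a bijection $\varphi\colon\mcP_1\to\mcP_2$.

In the formal case, we extend $y\mapsto y'$ recursively to all infinitely near points.
After blowing up two corresponding points, choose a bijection between the closed points of the two new lines.
We require it to match their intersections with corresponding older components and with corresponding members of $S_i$.

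Branches correspond bijectively to infinite sequences of successive infinitely near points that are eventually free.
Indeed, embedded resolution shows that the sequence of a branch is eventually free, and that distinct branches have distinct sequences.
Conversely, an eventually free sequence defines, on some good resolution $Y$, a regular formal curve $\Spec k[[t]]\to Y$ transverse to $Z$.
As $R$ is complete, $k[[t]]$ is finite over $R$, so this morphism is finite.
By Nakayama's lemma it is a closed immersion, and its image is the strict transform of a branch.
We thus obtain a bijection $\varphi$ in this case too.

In either case, resolve a finite set $S\subset\mcP_1$ by blowing up points over $Y_1$.
Blowing up the corresponding points over $Y_2$ resolves $\varphi(S)$ and gives the same weighted graph.
So $\varphi$ is equisingular.
\end{proof}

The compactness argument in the next proof is of the kind that Douady \cite{Douady} used for the absolute Galois group of $\CC(t)$.

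\begin{thm}\label{thm:realization}
Let $X_1$ and $X_2$ be surface singularities, let $\varphi\colon\mcP_1\to\mcP_2$ be an equisingular bijection, and let $u\in\hZ^\times$.
There is an isomorphism $G_1\to G_2$ that maps the meridians of every $p\in\mcP_1$ onto the $u$-th powers of the meridians of $\varphi(p)$.
\end{thm}
\begin{proof}
Replacing $(\zeta_n)_n$ by $(\zeta_n^u)_n$ in $K_2$ raises all meridians to the power $u$, so we may assume that $u=1$.
For a finite set $S\subset\mcP_1$, let $\mcM_S$ be the set of isomorphisms
\[ \pi_1(U_{1,S})\longrightarrow\pi_1(U_{2,\varphi(S)}) \]
that map the conjugacy class of meridians of $p$ to that of $\varphi(p)$ for every $p\in S$.
By Theorem~\ref{thm:comparison}, $\mcM_S$ is non-empty and both groups are topologically finitely generated.
The isomorphisms between two such groups form a profinite space, in which $\mcM_S$ is closed.
Hence $\mcM_S$ is compact.

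For $S\subset S'$, the kernel of $\pi_1(U_{1,S'})\to\pi_1(U_{1,S})$ is the closed normal subgroup generated by the meridians of $S'\setminus S$, and similarly on $X_2$.
Passing to quotients therefore gives continuous maps $\mcM_{S'}\to\mcM_S$.
The inverse limit of these non-empty compact Hausdorff spaces is non-empty.
By (\ref{eq:limit}), an element of the limit is an isomorphism $G_1\to G_2$.
It has the required property, because two elements of $G_2$ that are conjugate in every $\pi_1(U_{2,\varphi(S)})$ are conjugate in $G_2$, again by compactness.
\end{proof}

Let $\mcI$ be the set of all inertia groups in $G$ of branches on $X$, with $G$ acting by conjugation.
By the theorem of F.~K.~Schmidt \cite[Theorem~4.4.1]{EP}, the decomposition groups of two distinct rank one valuations of $\overline K$ intersect trivially.
Thus $\mcI$ is identified with the $G$-set of all extensions to $\overline K$ of the valuations $\ord_p$, and its set of orbits is $\mcP$.

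\begin{lem}\label{lem:topos}
A bijection $\mcP_1\to\mcP_2$ is induced by an equivalence of the \'etale topoi of $X_1$ and $X_2$ if and only if it is induced by an isomorphism $G_1\to G_2$ that maps $\mcI_1$ onto $\mcI_2$.
\end{lem}
\begin{proof}
By \cite[VIII, Theorem~7.9]{SGA4}, the points of the \'etale topos of $X$ are the geometric points of $X$, and their morphisms are the $X$-morphisms between strict henselizations.
Up to isomorphism, the generic point $\bar\eta=\Spec\overline K$ is the only one that specializes to every point.
Its automorphism group is $G$, and the open subgroups of $G$ are the stabilizers of elements of stalks at $\bar\eta$.
For a geometric point $\bar x$ over $x\in X$, the group $G$ acts transitively on the set of specializations from $\bar\eta$ to $\bar x$.
The stabilizers are trivial if $x$ is generic, are equal to $G$ if $x=\gtm$, and are the inertia groups of $x$ if $x\in\mcP$.
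Hence an equivalence of topoi gives an isomorphism of the pairs $(G_i,\mcI_i)$ with the same effect on branches.

For the converse, we describe a site for the topos in terms of $(G,\mcI)$.
Take the separated \'etale $X$-schemes $U$ of finite type, with the jointly surjective families as coverings.
By Zariski's main theorem, $U$ is a dense open subscheme of the normalization $X_T$ of $X$ in the \'etale $K$-algebra attached to the finite $G$-set $T=U(\overline K)$.
The points of codimension one of $X_T$ are the $G$-orbits of pairs $(t,I)\in T\times\mcI$.
The map $X_T\to X$ is \'etale at such a point exactly when $I$ fixes $t$.
Since $R$ is strictly henselian, each component of $X_T$ is local, and is \'etale at its closed point exactly when it is a copy of $X$.

Hence $U$ corresponds to a triple $(T,W,T_0)$ of the following kind.
The set $W\subset T\times\mcI$ is the complement of finitely many orbits, and $I$ fixes $t$ for every $(t,I)\in W$.
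The set $T_0\subset T$ consists of $G$-fixed points and satisfies $T_0\times\mcI\subset W$; it records the points of $U$ over $\gtm$.
Every such triple occurs.
Morphisms are the $G$-maps $T\to T'$ that carry $W$ into $W'$ and $T_0$ into $T_0'$.
A family is a covering exactly when it is jointly surjective on each of the three sets.
An isomorphism of the pairs $(G_i,\mcI_i)$ therefore gives an equivalence of sites, with the same effect on branches.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:topos} shows that (i) and (ii) are equivalent, and (ii) implies (iii) by passing to quotients.
Each of (iii) and (iv) implies (v), by Theorem~\ref{thm:reconstruction} and Definition~\ref{def:equising} with $S=\emptyset$.
If (v) holds, Lemma~\ref{lem:existence} gives an equisingular bijection.
Theorem~\ref{thm:realization} with $u=1$ then gives both (ii) and (iv).
The last assertion is Fact~\ref{fact:neumann}.
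\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Curve germs and analytic invariants}\label{sec:applications}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Two reduced germs of complex plane curves are equisingular exactly when a local homeomorphism of $\CC^2$ carries one to the other.
The same holds with the \'etale topology in place of the classical one.

\begin{cor}
Let $X$ be a formal or analytic surface singularity, for instance $\Spec k[[x,y]]$, and let $S_1,S_2\subset\mcP$ be finite.
Some self-equivalence of the \'etale topos of $X$ carries $S_1$ to $S_2$ if and only if $S_1$ and $S_2$ have good resolutions with isomorphic weighted graphs.
\end{cor}
\begin{proof}
Combine Theorem~\ref{thm:bijections} with Lemma~\ref{lem:existence}.
\end{proof}

An analytic singularity is \textit{taut} if it is determined by its weighted graph.
Laufer \cite{Laufer} listed all taut singularities.

\begin{cor}
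An analytic surface singularity is determined among analytic surface singularities by its \'etale topos if and only if it is taut.
The multiplicity is not an invariant of the \'etale topos.
\end{cor}
\begin{proof}
The first assertion is immediate from Theorem~\ref{thm:main}.
The singularities $x^2+y^7+z^{14}=0$ and $x^3+y^4+z^{12}=0$ are resolved by the weighted blow-ups with weights $(7,2,1)$ and $(4,3,1)$, respectively.
In each case the exceptional curve is smooth of genus $3$, with self-intersection number $-1$.
Their \'etale topoi are therefore equivalent, while their multiplicities are $2$ and $3$.
\end{proof}

Finally, one cannot mix the formal and analytic cases in Theorem~\ref{thm:main}.

\begin{cor}
The \'etale topoi of $\Spec\CC\{x,y\}$ and $\Spec\CC[[x,y]]$ are not equivalent.
\end{cor}
\begin{proof}
Otherwise there is an equisingular bijection $\varphi$ from the convergent branches to the formal ones.
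It preserves intersection numbers.
It also preserves smoothness, since a branch $p$ is smooth exactly when $p\cdot q=1$ for some $q$.

For $n\geq1$, let $p_n$ be the branch $y=\sum_{j=1}^n j!\,x^j$.
The formal branches $\varphi(p_n)$ are smooth, and $\varphi(p_n)\cdot\varphi(p_{n+1})=n+1$.
They have a common tangent, so in suitable coordinates they are the graphs of a Cauchy sequence of power series.
The limit is a formal branch $q$ with $q\cdot\varphi(p_n)\to\infty$.
Then $\varphi^{-1}(q)\cdot p_n\to\infty$, so the convergent equation of $\varphi^{-1}(q)$ vanishes on $y=\sum_{j\geq1}j!\,x^j$.
This is impossible, because that series diverges.
\end{proof}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fundamental groups of complements of branches}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For analytic singularities, Theorem~\ref{thm:comparison} below is classical.
We give the reduction of the general case to the analytic one, since we need to keep track of meridians.

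\begin{lem}\label{lem:base_change}
Let $R\to R'$ be a regular local homomorphism of strictly henselian noetherian local $\QQ$-algebras.
Let $U\subset\Spec R$ be open, with preimage $U'$.
Pull-back is an equivalence between the finite \'etale covers of $U$ and those of $U'$.
\end{lem}
\begin{proof}
Let $j\colon U\to\Spec R$ be the inclusion.
By Popescu's theorem \cite{Popescu}, $R'$ is a filtered colimit of smooth $R$-algebras.
Smooth base change \cite[XVI, Corollary~1.2]{SGA4} and passage to the limit show that base change to $R'$ commutes with $j_\ast$ on sheaves of sets, and with $R^1j_\ast$ on constant sheaves of finite groups.
Taking stalks at the closed points, we find that pull-back from $U$ to $U'$ is bijective on the corresponding sets $H^0$ and $H^1$.
The statement for $H^0$, applied to sheaves of morphisms between covers, gives full faithfulness.
The statement for $H^1$, applied to symmetric groups, gives essential surjectivity.
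\end{proof}

\begin{thm}\label{thm:comparison}
Let $X_i$ be surface singularities, and let $Y_i$ be good resolutions of finite sets $S_i\subset\mcP_i$.
The groups $\pi_1(U_{i,S_i})$ are topologically finitely generated.
For every isomorphism $\Gamma(Y_1,S_1)\to\Gamma(Y_2,S_2)$, there is an isomorphism $\pi_1(U_{1,S_1})\to\pi_1(U_{2,S_2})$ that matches the conjugacy classes of meridians of corresponding arrows.
\end{thm}
\begin{proof}
Plumbing along $\Gamma(Y,S)$ gives an oriented $3$-manifold $M$ with an oriented link $M_S$ whose components are indexed by $S$.
The pair is unchanged by blow-ups \cite{Mumford, Neumann}.
It suffices to identify $\pi_1(U_S)$ with the profinite completion of $\pi_1(M\setminus M_S)$, so that meridians correspond to positively oriented meridians up to conjugacy.

Suppose first that $X$ is analytic and $\zeta_n=e^{2\pi\sqrt{-1}/n}$.
The complement of $S\cup\{\gtm\}$ in a small representative of $X$ has the homotopy type of $M\setminus M_S$.
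By the Grauert--Remmert theorem \cite[XII, Theorem~5.4]{SGA1}, its finite covers extend uniquely to finite normal covers of the germ.
They therefore correspond to the finite \'etale covers of $U_S$.
A positive loop around a branch $p$ multiplies $f^{1/n}$ by $\zeta_n^{\ord_p(f)}$, so the meridians agree.

Next let $R\to R'$ be a regular local homomorphism between the rings of two surface singularities, respecting the chosen roots of unity.
For a branch $p$ of $R$, the ring $R'/pR'$ is reduced of dimension one, and its punctured spectrum is connected by Lemma~\ref{lem:base_change}.
So $pR'$ is a branch, with ramification index one over $p$.
A good resolution of $S$ pulls back to a good resolution with the same weighted graph.
Lemma~\ref{lem:base_change} identifies the two fundamental groups, together with their meridians.
Hence the assertion for $(R,S)$ is equivalent to the assertion for its pull-back to $R'$.

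Since $R$ is excellent, we may thus assume that it is complete.
Choose a finite extension $k[[x,y]]\subset R$.
Choose a reduced non-zero non-unit $h\in k[[x,y]]$ that lies in every $p\in S$, such that the extension is \'etale where $h\ne0$.
By finite determinacy \cite{Samuel}, we may assume after a change of coordinates that $h$ is a polynomial.
Let $k_0\subset k$ be a countable algebraically closed field containing its coefficients, and let $C_0$ be the henselization of $k_0[x,y]$ at the origin.

The homomorphism $C_0\to k[[x,y]]$ is regular.
By Lemma~\ref{lem:base_change}, the cover $\Spec R[1/h]$ descends to a connected cover of $\Spec C_0[1/h]$.
Let $R_0$ be the normalization of $C_0$ in this cover.
The ring $R_0\otimes_{C_0}k[[x,y]]$ is normal, and therefore equals $R$.
So $R_0\to R$ is regular.
The members of $S$ are minimal primes over $h$, so they come from branches of $R_0$.

Finally, embed $k_0$ in $\CC$ so that $\zeta_n$ maps to $e^{2\pi\sqrt{-1}/n}$ for all $n$.
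The ring $R':=R_0\otimes_{C_0}\CC\{x,y\}$ is the local ring of an analytic surface singularity, and $R_0\to R'$ is regular.
The assertion holds for $R'$, hence for $R_0$, and hence for $R$.
\end{proof}

\end{document}
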